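# Percolation of long polymers: the limiting threshold and the exponent 11/24

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider ideal polymers, i.e., independent random walks of $\ell$ segments, on the infinite square lattice. We prove that the critical segment density $\rho_c(\ell)$ for bond percolation converges to the threshold $\rho_*$ of a gas of planar Brownian paths, with an error of at most $\ell^{-11/24+o(1)}$. The site threshold of the same polymers obeys the same bound and lies below $\rho_c(\ell)$ by $\ell^{-11/24+o(1)}$, so no larger exponent can hold for both. The critical fraction of occupied bonds follows to all orders in $1/\ln\ell$. It vanishes as $2\pi\rho_*/\ln\ell$. The exponent comes from pairs of chains that almost touch.

PACS numbers: 05.40.Fb, 64.60.ah, 61.41.+e

---

When the objects in a percolation problem are much larger than the lattice spacing, one expects their threshold to approach that of a continuum model. For random walks, this expectation needs some care. A long planar walk covers a vanishing fraction of the region it explores, and two walks can come arbitrarily close without meeting. Here we identify the limit and find the exponent that governs the approach to it.

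The problem was posed by Gopalakrishnan, Schmittmann and Zia [1] as a model of a glassy membrane, which blocks a gas when its polymers percolate. In their simulations, the critical fraction $p_c$ of occupied bonds decreases with $\ell$. It reaches about $0.295$ at $\ell=256$, which they compared with a projected limit of $0.349$ for self-avoiding chains. The critical density $\rho_c$ rises from $\ln 2$, falls to about $0.67$, and rises again in finite samples. They attributed the last rise to the sample size and conjectured that the decrease continues indefinitely in an infinite system. These data do not decide whether either threshold tends to zero.

Later work on the planar model added numerical evidence [2]. On the rigorous side, Erhard, Martínez and Poisat [3] showed that Brownian paths have a nontrivial percolation transition, and Erhard and Poisat [4] anticipated that its threshold is continuous when the paths are thickened. For lattice walks, the leading asymptotics of the threshold are known in four or more dimensions [5]. The result closest to ours is that of Bi, Cai, Li and Zhang [6]. For walks of geometrically distributed length in three dimensions, they prove that the rescaled threshold converges to a Brownian one. Their theorem gives no rate and does not cover the plane. Like them, we thicken the paths, use Russo's formula, and replace a pivotal object by a chain of small ones. Comparing derivatives in this way goes back to Aizenman and Grimmett [7]. What is new here is a comparison accurate enough, in both directions, to determine an exponent.

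To define the model, let a Poisson number of simple random walks of $\ell$ steps, with mean $2\rho/\ell$, start from each site of $\mathbb Z^2$. Then $\rho$ is the number of segments per bond, as in [1]. We work directly in the infinite system. Let $\rho_c(\ell)$ be the threshold for an infinite cluster of occupied bonds, and $p_c(\ell)$ the probability that a bond is occupied at this density. Let $\rho_s(\ell)$ be the threshold for an infinite nearest-neighbor cluster of visited *sites*. Finally, start standard Brownian paths of unit duration from a Poisson process of intensity $\rho$ in the plane, and let $\rho_*\in(0,\infty)$ be their threshold.

**Theorem.** *As $\ell\to\infty$,*

$$|\rho_c(\ell)-\rho_*|+|\rho_s(\ell)-\rho_*|\le \ell^{-11/24+o(1)},\tag{1}$$

$$\rho_c(\ell)-\rho_s(\ell)=\ell^{-11/24+o(1)},\tag{2}$$

$$\big|\,p_c(\ell)-\big(1-e^{-\rho_* I(\ell)}\big)\big|\le \ell^{-11/24+o(1)},\tag{3}$$

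*where, with $\Lambda=8e^{3\pi/2}$ and Euler's constant $\gamma$,*

$$I(\ell)=2\pi\int_0^1\frac{(\Lambda\ell)^{-s}}{\Gamma(2-s)}\,ds=\frac{2\pi}{\ln(\Lambda\ell)+\gamma-1}+O(\ln^{-3}\ell).$$

By (2), the bound (1) is in fact an equality. The exponent has a simple interpretation. Cut two polymers of unit size into $r^{-2}$ blobs of size $r$ each. There are $r^{-4}$ pairs of blobs, and each pair is brought together by translations of total area $r^2$. The two strands of one polymer that leave the meeting point avoid the two strands of the other with probability $r^{35/12}$. Near misses therefore have weight $r^{11/12}$, and the lattice spacing is $r\sim\ell^{-1/2}$.

The proof follows this picture. We first bound the weight of near misses and show that they shift the threshold by essentially no more than this weight, which gives (1). We then establish the converse of both statements, which gives (2). Counting distinct bonds yields (3).

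Let us fix the notation. We rescale the lattice spacing to $a=\sqrt{2/\ell}$ and regard a polymer as a piecewise linear path $x(t)$, $0\le t\le1$. The polymers form a Poisson process $\omega$ of intensity $\rho\mu_\ell$, where $\mu_\ell$ gives weight $a^2$ to each starting site. The Brownian model is the case $\ell=\infty$, $a=0$. Throughout, $\ell$ is large or infinite, and the positive constants $c,C$ do not depend on it.

We write $R_x$ for the diameter of $x$, $d(x,y)$ for the distance between two polymers as sets, and $D(z,R)$ for a closed disc. Brackets $\langle\cdot\rangle$ average over a polymer $x$ started at the origin. An *arm* is a rescaled walk, or a Brownian path, of any duration. Under $\mu_\ell$, the position at any fixed step or time is uniformly distributed, and the two parts of the polymer issuing from it are independent arms. In particular, $\mu_\ell$ is invariant under time reversal.

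We write $f\preceq g$ if $f\le C_\eta r^{-\eta}g$ for every $\eta>0$ and small $r$, and put $\lambda=\ln(1/r)$. Displacements have Gaussian tails, uniformly in $\ell$. For $r\ge a$, the probability that a polymer moves more than $\lambda\sqrt\tau$ in some interval of length $\tau\ge r^2$ is thus smaller than any power of $r$. We call such polymers *fast*. Also, an arm stays in a disc of radius $b\ge a$ for a time $\tau$ with probability at most $Ce^{-c\tau/b^2}$.

Four known results will be used repeatedly.

(a) *Strong approximation* [8], applied to the two independent diagonal coordinates of the walk. A Brownian path from $z$ and a polymer from the site nearest to $z$ can be coupled so that they stay within $\sigma=Ca\ln\ell$ of each other at all times, except with probability $\ell^{-2}$.

(b) *The Beurling estimate* [9]. An arm starting within $h\ge a$ of a set $K$ of diameter at least $H$ travels a distance $H$ without meeting $K$ with probability at most $C\sqrt{h/H}$. Here $K$ may be a path (a lattice path if $\ell<\infty$), and hence also a disc or the exterior of one.

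(c) *Intersection exponents* [10,11]. Start $2+k$ Brownian arms independently and uniformly on the unit circle, and stop them at a large radius $M$. The probability that the first two avoid the other $k$ lies between constant multiples of $M^{-2\zeta_k}$, where $\zeta_1=1$ and $\zeta_2\equiv\zeta=35/24$.

(d) *The Mecke and Russo formulas* [12]. The expected sum of a function over ordered $k$-tuples of distinct polymers equals its expectation in $\omega+x_1+\dots+x_k$, integrated against $(\rho\mu_\ell)^{\otimes k}$. For an increasing event determined by a class of polymers of finite measure, let $\psi(x)$ be the probability that it fails for $\omega$ and holds for $\omega+x$. The derivative of its probability with respect to the intensity of any class is the integral of $\psi$ over that class.

We begin with the weight of *near misses*, and claim that

$$\delta_\ell(r)\equiv\big\langle\mu_\ell\{y:0<d(x,y)\le r\}\big\rangle\preceq r^{11/12}\qquad(r\ge a).\tag{4}$$

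For this we need a uniform version of (c). If $2+k$ arms start anywhere in $D(0,h)$, with $h\ge a$ and $k=1,2$, and run for a time $\tau$, then

$$P(\text{the first two avoid the other }k)\le C_\eta\,(h^2/\tau)^{\zeta_k-\eta}.\tag{5}$$

Brownian arms hit the circle of radius $2h$ with bounded density, so they avoid each other up to radius $Mh$ with probability at most $CM^{-2\zeta_k}$. For walks, fix $M$, let $h/a\to\infty$, and couple them to Brownian arms. If the latter meet before radius $Mh$, the walks come within $o(h)$ of each other. By (b), the probability that they do so and still fail to meet before radius $2Mh$ is $o(1)$. For $M$ large, and then $h/a$ large, avoidance up to radius $2Mh$ thus has probability at most $(3M)^{-2\zeta_k+\eta}$.

Iterating with the Markov property bounds avoidance up to radius $H$ by $C_\eta(h/H)^{2\zeta_k-\eta}$. The finitely many scales near $a$ affect only the constant. Taking $H=\sqrt\tau/\ln(\tau/h^2)$ and using the confinement bound gives (5).

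To prove (4), discard fast polymers and take a grid of times with spacing between $r^2/2$ and $r^2$. In a near miss, $|x(s)-y(t)|\le3\lambda r$ for some grid times $s,t$. For given $s,t$, these relative positions have measure at most $C\lambda^2r^2$. Cut the polymers at $s$ and $t$. Let $m\le m'$ be the durations of their respective shorter arms, and write $\bar m=\max(m,r^2)$, and likewise $\bar m'$.

Apply (5) to all four arms up to time $m$. They are then within $C\lambda\sqrt{\bar m}$ of each other, and three of them continue at least until $m'$. If $\bar m'\ge2\bar m$, apply (5) again to these three. In either case, the probability of avoidance is $\preceq(r^2/\bar m)^{\zeta}(\bar m/\bar m')$. Since $1<\zeta<2$, summation over the grid gives

$$\delta_\ell(r)\preceq r^2\sum_{1\le i\le j\le 2r^{-2}}i^{-\zeta}\,\frac ij\le Cr^{2\zeta-2}=Cr^{11/12}.$$

Next, we ask how far near misses can *move the threshold*. For $0\le r\le1$, let $\rho_c(\ell,r)$ be the threshold when polymers within distance $r$ are linked. Thus

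$$\rho_c(\ell,0)=\rho_c(\ell),\qquad \rho_c(\ell,a)=\rho_s(\ell),\qquad \rho_c(\infty,0)=\rho_*.$$

We interpolate between ranges as follows. Polymers with $d\le r/2$ are always linked. Each pair with $r/2<d\le r$ carries an independent coin, which links it with probability $\alpha$. We also allow polymers to be labeled *defective*, independently of one another but possibly depending on their paths, with a small probability $\phi$. Defective polymers are kept with probability $\beta$.

The source $\Sigma=D(0,10)$ and the target $T=\{|z|\ge n\}$ are linked to the polymers that meet them. Let $A$ and $Z$ be their clusters, including $\Sigma$ and $T$ themselves. Let $\theta$ be the probability that they are joined, and put $\Pi=\partial_\rho\theta$. This event depends only on polymers meeting $D(0,n+1)$, so (d) applies. The system percolates exactly when $\lim_{n\to\infty}\theta>0$.

For $w\in\mathbb Z^2$, now a coarse lattice, a *$w$-ring* is a nondefective polymer that lies in $\{1<|z-w|<2\}$ and separates $w$ from infinity. Rings have three properties.

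(i) The $w$-rings have measure at least $c_0>0$. Indeed, every path uniformly close to a suitable self-crossing loop has the required shape, so this follows from (a) when $\phi$ is small.

(ii) Rings of neighboring centers intersect, and no polymer is a ring for two centers. Both facts follow because a $w$-ring crosses every ray from $w$, in particular the two rays along the line through the centers.

(iii) If $A$ or $Z$ meets $D(w,1)$, it is linked to every $w$-ring. To see this, join its linked polymers by segments of length at most $r$. The resulting connected set crosses the annulus and so meets the ring. The ring therefore meets a member of the cluster or passes within $r/2$ of one of its polymers.

By (i) and (ii), the rings alone percolate for large $\rho$. For small $\rho$ nothing percolates. Given $x$ and the shape of $y$, the positions with $d(x,y)\le1$ have measure at most $C(1+R_x)^2(1+R_y)^2$, so the expected number of chains of $k$ distinct polymers from $\Sigma$ is at most $C(C\rho)^k$. Hence all our thresholds lie well inside a fixed compact interval of $(0,\infty)$. We keep $\rho$ in this interval. Constants are then also independent of $\rho,\alpha,\beta,r$ and $n$.

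Let $F(u,R)$ be the event that $A$ and $Z$ are distinct and both meet $D(u,R)$. The estimate on which everything else rests is

$$\sum_{u\in\mathbb Z^2}P(F(u,R))\le e^{CR}\,\Pi\qquad(R\ge1).\tag{6}$$

Take a nearest-neighbor path $w_1,\dots,w_k$ in $\mathbb Z^2$. Let $E_j$ be the event that $A$ and $Z$ are distinct, that they meet $D(w_1,1)$ and $D(w_k,1)$ respectively, and that each of $w_1,\dots,w_j$ has a ring. By (ii) and (iii), $E_k$ is empty.

Add a $w_j$-ring to a configuration in $E_{j-1}\setminus E_j$. Either the ring joins $\Sigma$ to $T$, or the new configuration lies in $E_j$ and has exactly one $w_j$-ring. Let $\Pi_w$ be the integral of $\psi$ over the $w$-rings. Integrating over the added ring and using (d), we obtain

$$c_0\,P(E_{j-1}\setminus E_j)\le\Pi_{w_j}+\rho^{-1}P(E_j).$$

Iteration gives $P(E_0)\le C^k\sum_j\Pi_{w_j}$. The event $F(u,R)$ is covered by at most $CR^4$ events of the type $E_0$, whose paths have length at most $CR$ and lie in $D(u,CR)$. Since $\sum_w\Pi_w\le\Pi$ by (ii), summation over $u$ proves (6).

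Now let $u$ be the point of $\mathbb Z^2$ nearest to $x(0)$. If adding $x$ joins $\Sigma$ to $T$, then $\omega\in F(u,R_x+2)$. By (6) and the Cauchy–Schwarz inequality,

$$\partial_\beta\theta\le C\big\langle \mathbf 1_{\rm defective}\,e^{CR_x}\big\rangle\,\Pi\le C\sqrt\phi\;\Pi.\tag{7}$$

Similarly, $\partial_\alpha\theta$ is the expected number of *pivotal* coins, those whose outcome decides whether $\Sigma$ and $T$ are joined. If the coin of $x,y$ is pivotal in $\omega+x+y$, then $\omega\in F(u,R_x+R_y+3)$. So (d) and (6) give

$$\partial_\alpha\theta\le C\,[\Delta(r)-\Delta(r/2)]\,\Pi,\qquad \Delta(r)=\Big\langle\int_{0<d(x,y)\le r}e^{C(R_x+R_y)}\mu_\ell(dy)\Big\rangle.\tag{8}$$

Diameters have all exponential moments, so Hölder's inequality and (4) give $\Delta(r)\preceq r^{11/12}$ for $r\ge a$.

An inequality $\partial_\alpha\theta\le\kappa\,\partial_\rho\theta$ integrates along a line to $\theta(\rho,\alpha=1)\le\theta(\rho+\kappa,\alpha=0)$. Apply this at the ranges $r,r/2,\dots,2^{-j}r$. The increments of $\rho$ add up to at most $C\Delta(r)$. Let $j\to\infty$ at fixed $n$, where only finitely many polymers matter, and then let $n\to\infty$. The result is

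$$0\le\rho_c(\ell,0)-\rho_c(\ell,r)\preceq r^{11/12}\qquad(r\ge a).\tag{9}$$

For $\ell=\infty$, this is the planar case of the continuity anticipated in [4], with a rate.

To deduce (1), couple each Brownian path to a lattice polymer by (a), and call both defective if they separate by more than $\sigma$. By (7), deleting the defective paths raises either threshold by at most $C/\ell$. If two of the remaining paths intersect in one model, their partners are within $2\sigma$ in the other. Therefore

$$\rho_c(\infty,2\sigma)\le\rho_c(\ell,0)+C/\ell,\qquad \rho_c(\ell,2\sigma)\le\rho_c(\infty,0)+C/\ell.$$

Combining these with (9), at $r=2\sigma$ and at $r=a$, proves (1) and the upper bound in (2).

For the *lower bound* in (2), we must produce near misses in a prescribed position. Fix $h<1/10$, and take points $v,v'$ with midpoint $o$, where $|v-v'|$ lies between $10h$ and a fixed constant. Call $(x,x')$ a *junction* if $x$ lies within $h$ of the segment $[v,o]$ and separates $v$ from infinity, while $x'$ does the same for $[o,v']$ and $v'$. We claim that, uniformly in $v,v'$,

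$$\mu_\ell^{\otimes2}\{\text{junctions with }d(x,x')=a\}\ge\ell^{-11/24-o(1)}.\tag{10}$$

We treat Brownian paths first, by separation and second moment arguments of the kind developed in [11,13]. Call a junction *stable* if it remains one under all uniform perturbations of size $h/100$. For a disjoint stable junction, let $X$ be the area of

$$\{(s,t)\in[1/3,2/3]^2:\ |x(s)-x'(t)|\le r\}.$$

For all other pairs put $X=0$. We shall show that

$$\int X\,d\mu_\infty^{\otimes2}\succeq r^{2+2\zeta},\qquad \int X^2\,d\mu_\infty^{\otimes2}\preceq r^{6+2\zeta}.\tag{11}$$

Start one pair of arms from each of two points at unit distance. Let $q(M)$ be the probability that the pairs avoid each other up to distance $M$ from the first point. Then $q(M)$ is comparable to $M^{-2\zeta}$. The upper bound was noted after (5). For the lower bound, condition on one pair in (c). By Jensen's inequality, giving the other pair a common uniform starting point can only raise the probability of avoidance. Then exchange the roles of the pairs. The two starting points are at most $2$ apart, so scaling gives $q((M-1)/2)\ge cM^{-2\zeta}$.

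Let $q_\kappa(M)$ be the probability that, in addition, every tip is at least $\kappa M$ from the other pair. By (b),

$$c\,q(M)\le q(2M)\le q_\kappa(M)+C\sqrt\kappa\,q(M).$$

Thus $q_\kappa(M)\ge cM^{-2\zeta}$ for a small fixed $\kappa$.

For the first moment, put $o=0$, with $v$ on the negative horizontal axis. Cut the paths at $z=x(s)$ and $z'=x'(t)$. Restrict to $|z|\le h/100$ and $r/2\le|z-z'|\le r$, a set of measure $cr^2$. We steer the four arms in three stages.

First, run them to distance $b=1/\lambda$ from $z$. With probability at least $cr^{2\zeta}$, the pairs are disjoint and their tips are separated as above.

Second, since the pairs are connected and disjoint, their tips do not alternate around the circle. Interpolate the four polar angles linearly, preserving their cyclic order, as the radius grows from $b$ to $2b$, so that the first pair ends on the left and the second on the right. Continue radially to $z\mp(4b,0)$. The angular gaps between the pairs stay at least $\kappa$, and the slopes are bounded. Each of these guiding curves therefore stays $c\kappa b$ away from the guides and the past of the other pair. The arms follow their guides to within a small fraction of this distance with probability at least $c$. By the confinement bound, requiring the first two stages to end by time $1/10$ loses a probability of at most $Ce^{-c\lambda^2}$, which is negligible.

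Third, keep the pairs on opposite sides of the vertical strip of half-width $3b$ about $z$. With probability at least $c$, an arm doubles its horizontal distance $H$ from $z$ in time $H^2$, while staying within $H/10$ of the corresponding horizontal segment. After $O(\ln\lambda)$ doublings, $H$ lies between $h/4$ and $h/2$, and a time of at least $1/5$ remains. With probability at least $c$, the arm spends this time close to a fixed curve that runs along the axis and ends in a self-crossing loop of size $h/2$ around $v$ or $v'$. The outcome is a disjoint stable junction. This stage costs only a power of $\lambda$, which proves the first half of (11).

For the second moment, discard fast paths and consider two pairs of times, $(s_1,t_1)$ and $(s_2,t_2)$. By symmetry, assume $m=|s_1-s_2|\le m'=|t_1-t_2|$. The positions $x(s_1),x'(t_1)$ range over a set of measure at most $Cr^2$. Around each of the two contacts, take the four short arms of duration $m/3$.

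The piece of $x'$ between its short arms lasts at least $m'/3$. Given all the short arms, the offset $x(s_2)-x'(t_2)$ therefore has density at most $C/m'$. For each offset of size at most $r$, avoidance among the short arms costs $\preceq(r^2/\bar m)^\zeta$ at each contact, independently. The four outer pieces of the paths start within $C\lambda\sqrt{\bar m}$ of each other and last at least $2/9$. By (5), they cost $\preceq\bar m^\zeta$. Altogether, since $\zeta>1$,

$$\int X^2\,d\mu_\infty^{\otimes2}\preceq r^2\int_0^1\!dm\int_m^1\!dm'\;\frac{r^2}{m'}\Big(\frac{r^2}{\bar m}\Big)^{2\zeta}\bar m^{\zeta}\preceq r^{6+2\zeta}.$$

By (11) and Cauchy–Schwarz, stable Brownian junctions with $0<d\le r$ have measure $\succeq r^{11/12}$. Take $r=\ell^{-1/2+\eta}$ with $\eta$ small. By (4), those with $d\le2\sigma$ are a negligible part, and so are those with a defective member. The coupling (a) thus yields lattice pairs with $0<d\le2r$, of measure at least $\ell^{-11/24}$.

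In each such pair, translate $x'$ toward $x$ by lattice steps, stopping one step before they first meet. The distance is now $a$, and by stability the pair is a junction. At most $C\ell^{2\eta}$ translations occur, and each preserves $\mu_\ell$. Since $\eta$ is arbitrary, (10) follows.

It remains to make these junctions *pivotal*. Take $r=a$ and no defects, so that $\alpha$ interpolates between bond and site percolation. Our goal is the converse of (8),

$$\partial_\alpha\theta\ge\ell^{-11/24-o(1)}\,\Pi,\tag{12}$$

uniformly in $\rho$, $\alpha$ and large $n$. As in (7), polymers with $R_x+2>R$ contribute at most $C\langle\mathbf 1_{R_x+2>R}\,e^{CR_x}\rangle\Pi$ to $\Pi$. Fix $R$ so large that this is below $\Pi/2$. Then $\Pi\le C\sum_uP(F(u,R))$.

Let $B_u=D(u,R)$ if this disc misses $\Sigma$ and $T$, and $B_u=D(u,R+1)$ otherwise. For large $n$, no $B_u$ meets both. Let $\nu_u$ be the unit mass on the object $\Sigma$ if $\Sigma$ meets $B_u$. Otherwise, let it be the restriction of $\rho\mu_\ell$ to polymers meeting $B_u$. Define $\nu'_u$ in the same way with $T$, and set $R_\Sigma=R_T=0$. Let $g_u(y,y')$ be the probability that no polymer of $\omega$ meets $B_u$ and that, in $\omega+y+y'$, the clusters $A$ and $Z$ are distinct, with $y\in A$ and $y'\in Z$.

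On $F(u,R)$, follow a chain from $\Sigma$ to its first member $y$ that meets $B_u$, and a chain from $T$ to its first such member $y'$. These chains survive the deletion of all other polymers meeting $B_u$. The polymers meeting $B_u$ are independent of the rest, and are absent with probability at least $c$. By (d), therefore,

$$\Pi\le C\sum_u\iint g_u\,d\nu_u\,d\nu'_u.\tag{13}$$

Only disjoint pairs contribute to (13). For $a\le\varepsilon<1$, let $B_u^-$ be $B_u$ with its radius reduced by $\varepsilon$. Call a disjoint pair *bad* if $d(y,y')\le\varepsilon$ or if one member misses $B_u^-$. We use (6) once more, to discard the bad pairs.

Consider the bad pairs with $k-1\le R_y+R_{y'}<k$. Their measure is at most $Ce^{-ck^2}$, by the Gaussian tails. It is also at most $Ck^4\varepsilon^{1/4}$. For two polymers within $\varepsilon$ of each other, this follows from (4). In all other cases, a polymer comes within $\varepsilon$ of one of the sets $B_u^-$, $\Sigma$, $T$ and misses it. By time reversal, we may assume that the approach occurs in its first half. Then (b) with $H=\sqrt\varepsilon$, together with the confinement bound, gives a probability of at most $C\varepsilon^{1/4}$ for each starting point.

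The event defining $g_u$ implies $\omega\in F(u,R+2+k)$. By (6), bad pairs thus contribute at most

$$C\,\Pi\sum_{k\ge1}\min\big(e^{-ck^2},\,k^4\varepsilon^{1/4}\big)\,e^{C(R+2+k)}$$

to the right side of (13). Fix $\varepsilon$ so small that this is below $\Pi/2$. Then (13) holds, with twice the constant, when restricted to the remaining *good* pairs.

For a good pair, choose $v\in y\cap B_u^-$ and $v'\in y'\cap B_u^-$ at minimal distance, and set $h=\varepsilon^2/[16(R+1)]$. Every point $z$ of $[v,o]$ is at least $2h$ from $y'$. This is clear if $|z-v|\le\varepsilon/2$. Otherwise, $z$ is at least $\varepsilon/2$ from $y'\cap B_u^-$, by minimality. Moreover, the squared radius of $B_u^-$ exceeds $|z-u|^2$ by at least $|z-v||z-v'|\ge\varepsilon^2/4$, so $z$ is at least $2h$ from the complement of $B_u^-$. In the same way, $[o,v']$ is at least $2h$ from $y$.

Now let $a<h$. On the event defining $g_u$, add a junction $(x,x')$ with $d(x,x')=a$. Both new polymers are more than $a$ from the complement of $B_u$. Also $d(x,y')>a$ and $d(x',y)>a$. The connected set $y$ contains $v$ and leaves the $h$-neighborhood of $[v,o]$, because it is either $\Sigma$ or linked to an object outside $B_u$. Hence $y$ meets $x$, and likewise $y'$ meets $x'$. The coin of $x,x'$ is therefore pivotal.

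In the resulting configuration, at most four polymers meet $B_u$, so the Mecke formula counts it at most $4!$ times for each $u$. A given pair $x,x'$ lies inside a bounded number of discs $B_u$. Multiplying (13), restricted to good pairs, by (10) now gives (12). Integrating (12) along a line as before, and letting $n\to\infty$, we find $\rho_c(\ell)-\rho_s(\ell)\ge\ell^{-11/24-o(1)}$. This completes the proof of (2).

Finally, we pass from the density to the *bond occupancy*. Let $\mathcal B_\ell$ be the mean number of distinct bonds in a polymer. The number of polymers using a given bond is Poisson with mean $\rho\mathcal B_\ell/\ell$, so

$$p_c(\ell)=1-\exp[-\rho_c(\ell)\,\mathcal B_\ell/\ell].\tag{14}$$

Antal, Hilhorst and Zia [14] studied $\mathcal B_\ell$ by generating functions and found $\mathcal B_\ell\sim2\pi\ell/\ln8\ell$. We redo the calculation with the error term needed here.

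By time reversal, $\mathcal B_\ell-\mathcal B_{\ell-1}$ is the probability that the bond of the first step is not used in the next $\ell-1$ steps. Let $G(z)=\sum_j\binom{2j}{j}^2(z/4)^{2j}$ generate the returns to the origin, so that $(G-1)/z$ generates the visits to a given neighbor. The traversals of a bond form a renewal process, with generating function

$$U(z)=1+\frac z4\Big(G+\frac{G-1}z\Big)=\frac{3+(1+z)G(z)}4.$$

The renewal equation then gives $\sum_\ell\mathcal B_\ell z^\ell=z/[(1-z)^2U(z)]$.

The elliptic integral $G$ is analytic off the real rays $|z|\ge1$ and has logarithmic singularities at $\pm1$. Since $1-1/U$ is a probability generating function, $|U|\ge1/2$ in the unit disc. Also $U\to3/4$ at $z=-1$, while near $z=1$,

$$U(z)=\frac1{2\pi}\ln\frac{\Lambda}{1-z}+O\big(|(1-z)\ln(1-z)|\big).$$

Hence $U$ has no zeros in a slightly larger slit disc, where

$$\sum_\ell\mathcal B_\ell z^\ell=2\pi\int_0^1\Lambda^{-s}(1-z)^{s-2}\,ds+O\big(|1-z|^{-1}\big).$$

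A function that is analytic and $O(|1-z|^{-1})$ in such a domain has bounded coefficients [15]. The coefficient of $z^\ell$ in $(1-z)^{s-2}$ is $\ell^{1-s}/\Gamma(2-s)+O(1)$, uniformly for $0\le s\le1$. Thus $\mathcal B_\ell/\ell=I(\ell)+O(1/\ell)$, and (3) follows from (1) and (14). The second form of $I$ comes from $1/\Gamma(2-s)=1+(1-\gamma)s+O(s^2)$. The theorem is proved. ∎

To summarize, the two measures of the threshold introduced in [1] behave differently for long chains. The critical density has a positive, finite limit, and beyond a given $\ell$ it varies by no more than $\ell^{-11/24+o(1)}$. The critical occupancy vanishes as $2\pi\rho_*/\ln\ell$, so its proximity to the value projected for self-avoiding chains does not persist. Since $-dI/d\ln\ell$ is of order $\ln^{-2}\ell$, (3) also proves the observed decrease of $p_c$ in an asymptotic form: for every $\eta>0$ and all large $\ell$, we have $p_c(\ell')<p_c(\ell)$ whenever $\ell'\ge\ell+\ell^{13/24+\eta}$.

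Some questions remain open. We have not determined the value of $\rho_*$ or the sign of $\rho_c(\ell)-\rho_*$, so the conjecture of [1] that $\rho_c$ has a single extremum is not settled. Our lower bound shows that, for each large $\ell$, at least one of the bond and site thresholds deviates from $\rho_*$ by $\ell^{-11/24+o(1)}$. We expect that both do, but have not proved it.

We close with the implications for the membrane model. At any fixed mass density above $\rho_*$, sufficiently long chains percolate, although they occupy a vanishing fraction of the bonds. Below $\rho_*$, sufficiently long chains do not. Simulations aimed at $\rho_*$ should allow for a correction in $\ell^{-11/24}$, and the gap (2) offers a test of this exponent that needs no knowledge of $\rho_*$. Our rings rely on planarity, so a rate for the three-dimensional limit of [6] would require a further argument.

---

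[1] M. Gopalakrishnan, B. Schmittmann and R. K. P. Zia, J. Phys. A **37**, L337 (2004); cond-mat/0404266.

[2] B. Schmittmann, M. Gopalakrishnan and R. K. P. Zia, J. Phys.: Condens. Matter **17**, S1817 (2005); Y. Wu, B. Schmittmann and R. K. P. Zia, J. Phys. A **41**, 025004 (2008).

[3] D. Erhard, J. Martínez and J. Poisat, arXiv:1311.2907.

[4] D. Erhard and J. Poisat, arXiv:1503.01712, Sec. 1.3.

[5] Y. Bi, Z. Cai, X. Li, B. Ráth and Y. Zhang, arXiv:2510.14734.

[6] Y. Bi, Z. Cai, X. Li and Y. Zhang, arXiv:2612.30732.

[7] M. Aizenman and G. Grimmett, J. Stat. Phys. **63**, 817 (1991). For continuum models, see M. Franceschetti, M. D. Penrose and T. Rosoman, arXiv:1007.3322.

[8] J. Komlós, P. Major and G. Tusnády, Z. Wahrsch. Verw. Gebiete **32**, 111 (1975); **34**, 33 (1976).

[9] G. F. Lawler and V. Limic, *Random Walk: A Modern Introduction* (Cambridge, 2010), Ch. 6; G. F. Lawler, *Conformally Invariant Processes in the Plane* (AMS, 2005), Ch. 3.

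[10] G. F. Lawler, O. Schramm and W. Werner, *Values of Brownian intersection exponents III*, math/0005294, Theorem 1.2.

[11] G. F. Lawler, O. Schramm and W. Werner, *Sharp estimates for Brownian non-intersection probabilities*, math/0101247, Theorem 1.1.

[12] G. Last and M. Penrose, *Lectures on the Poisson Process* (Cambridge, 2017), Chs. 4 and 19.

[13] G. F. Lawler, *Hausdorff dimension of cut points for Brownian motion*, Electron. J. Probab. **1**, no. 2 (1996).

[14] T. Antal, H. J. Hilhorst and R. K. P. Zia, J. Phys. A **35**, 8145 (2002).

[15] P. Flajolet and R. Sedgewick, *Analytic Combinatorics* (Cambridge, 2009), Theorems VI.3 and VI.5.
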